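\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{geometry}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}
\newtheorem{ques}{Question}
\newtheorem{mythm}{Theorem}
\renewcommand{\themythm}{\Alph{mythm}}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{rem}{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\e}{\varepsilon}
\newcommand{\Prob}{\mathrm{Prob}}
\newcommand{\asdim}{\operatorname{asdim}}

\title{On growth and dimension of almost Hilbertian spaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cornulier, Tessera and Valette conjectured that a finitely generated group that embeds quasi-isometrically into Hilbert space is virtually abelian. We settle the almost isometric case of the underlying growth problem, with no symmetry assumption. There is an absolute constant $\e_0>0$ such that every graph of bounded degree whose large balls embed into Hilbert space with relative error $\e_0$ is doubling, and has polynomial growth of degree at most a constant times its asymptotic dimension. For graphs this fails at distortion $\sqrt3$. For groups it gives the conjecture at small distortion; the case of arbitrary distortion is not settled here. We also show that if all asymptotic cones of a geodesic space of bounded geometry are CAT$(0)$, then their dimensions are finite and uniformly bounded. This applies to every asymptotically CAT$(0)$ group.

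\vspace*{2mm}\noindent 2020 Mathematics Subject Classification: 51F30, 20F65, 46B85, 54F45.

\vspace*{2mm}\noindent Keywords and Phrases: bounded geometry, distortion, doubling spaces, asymptotic cones, barycenters, Gaussian projections.
\end{abstract}

\tableofcontents

\section{Introduction}

Let $(X,d)$ be a geodesic metric space, and write $B(x,r)$ for its closed balls. We say that $X$ has \textit{bounded geometry} if there are a subset $V\subseteq X$ and a constant $\kappa$ such that every point of $X$ is within distance $\kappa$ of $V$ and
\[
\sup_{x\in X}|V\cap B(x,r)|<\infty\qquad\text{for every } r>0.
\]
Examples include connected graphs of bounded degree, complete Riemannian manifolds with Ricci curvature bounded below, and proper geodesic spaces with a proper cocompact isometric action of a discrete group. The \textit{growth} of $X$ is the growth in $r$ of the supremum above.

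Bounded geometry limits the dimension of $X$ at each fixed scale, but usually says little about its dimension as the scale goes to infinity. We show that it says a great deal when $X$ looks, at every large scale, like a subset of a Hilbert space or like a nonpositively curved space. No dimension is prescribed for these model spaces.

\paragraph{Almost isometric embeddings into Hilbert space}

The following conjecture dates from 2007. See \cite{Kra} for a recent discussion.

\begin{conj}[Cornulier, Tessera and Valette \cite{CTV}]\label{conj}
A finitely generated group that embeds quasi-isometrically into a Hilbert space is virtually abelian.
\end{conj}

It is known for non-amenable groups, which contain quasi-isometrically embedded binary trees \cite{BS} and hence do not embed \cite{Bou}. It is also known for amenable groups with Shalom's property $H_{FD}$, such as polycyclic groups \cite{CTV}. Since this covers virtually nilpotent groups, Gromov's theorem \cite{Gro81} makes the conjecture a problem about growth: one must show that an embeddable group has polynomial growth. We study this problem for arbitrary spaces, when the embedding is close to an isometry.

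\begin{defn}
A \textit{chart with error $\eta$} on a subset $B\subseteq X$ is a map $\varphi\colon B\to\ell^2$ such that
\[
\big|\,\|\varphi(y)-\varphi(z)\|-d(y,z)\,\big|\le\eta\qquad\text{for all } y,z\in B.
\]
We say that $X$ is \textit{$\e$-Hilbertian} if there is $r_0$ such that every ball of radius $r\ge r_0$ has a chart with error $\e r$.
\end{defn}

The charts of different balls need not be related. In particular, $X$ is $\e$-Hilbertian as soon as there are a map $f\colon X\to\ell^2$ and a constant $K$, however large, with
\begin{equation}\label{eq:global}
d(y,z)-K\le\|f(y)-f(z)\|\le(1+\e/4)\,d(y,z)+K\qquad\text{for all } y,z\in X.
\end{equation}
Our main result is the following.

\begin{mythm}\label{A}
There are absolute constants $\e_0>0$ and $C$ with the following property. Let $X$ be an $\e_0$-Hilbertian geodesic space of bounded geometry. Then $N=\asdim X$ is finite, and for all large $r$, every ball of radius $r$ in $X$ is covered by $2^{C(N+1)}$ balls of radius $r/2$. In particular, $X$ has polynomial growth of degree at most $C(N+1)$.
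\end{mythm}

\begin{rem}
The space $\R^N$ shows that the dependence on $N$ is optimal up to the value of $C$. Some bound on the distortion is also necessary. Consider the comb, the tree of maximal degree $3$ obtained by attaching a ray to every integer point of a line. Write $(i,t)$ for the point at height $t$ on the $i$-th ray. Sending it to $ie+te_i$, where $e$ and the $e_i$ are orthonormal, gives an embedding with distortion $\sqrt3$. Yet the points $(i,r)$ with $|i|\le r$ lie in a ball of radius $2r$ and are $2r$-separated, so the comb is not doubling. Finally, $\ell^2$ cannot be replaced by $\ell^1$, which contains the $3$-regular tree isometrically.
\end{rem}

Two classical results are close in spirit. Gromov proved that a compact subset of Euclidean space whose length metric exceeds the ambient metric by a factor less than $\pi/(2\sqrt2)$ is contractible \cite[1.14 and Appendix A]{Gro99}. This holds in every dimension, but gives no bound on growth. Reifenberg's theorem \cite{Rei} describes sets that are close to planes at all scales, but the dimension of the planes is part of its hypothesis.

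For groups, Theorem \ref{A} has the following consequence.

\begin{mythm}\label{B}
A group acting properly and cocompactly by isometries on a proper $\e_0$-Hilbertian geodesic space is virtually abelian. In particular, this holds for a finitely generated group that has a word metric satisfying \eqref{eq:global} with $\e=\e_0$.
\end{mythm}

This falls short of Conjecture \ref{conj}, in which the distortion is arbitrary. Our argument makes no use of the group until the last step, so by the example of the comb it cannot reach the general case.

\paragraph{Asymptotically CAT$(0)$ spaces}

Following Kar \cite{Kar}, a geodesic space is \textit{asymptotically CAT$(0)$} if all its asymptotic cones are CAT$(0)$. A group is asymptotically CAT$(0)$ if it acts properly and cocompactly on a proper such space. The class contains hyperbolic groups, CAT$(0)$ groups and cocompact lattices in $\widetilde{\mathrm{SL}_2(\R)}$.

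Kar proved that these groups are of type $FP_\infty$, and Zaremsky \cite{Zar} that they act on contractible Rips complexes. For a proper cocompact CAT$(0)$ space, Kleiner \cite{Kle} showed that the cones are finite-dimensional. For general spaces, the dimension of the cones is bounded by the Assouad--Nagata dimension \cite{DH}. Finiteness of the latter is also the additional hypothesis under which Durham, Minsky and Sisto \cite{DMS} construct $\mathcal Z$-structures for asymptotically CAT$(0)$ groups. We bound the dimension of the cones with no such hypothesis. The result holds for uniformly convex cones in the sense of \cite{NS}, recalled in Definition \ref{def:convex}.

\begin{mythm}\label{C}
Let $X$ be a geodesic space of bounded geometry. Suppose that all its asymptotic cones are CAT$(0)$ or, more generally, that they are all $(p,c)$-uniformly convex for some fixed $p$ and $c$. Then there is an integer $n<\infty$, with $n\le\asdim X$, such that every compact subset of every asymptotic cone of $X$ has topological dimension at most $n$.
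\end{mythm}

The asymptotic dimension of $X$ is not assumed to be finite. By \cite[Theorem A]{Kle}, the geometric dimension of a complete CAT$(0)$ space is the supremum of the topological dimensions of its compact subsets. Hence the cones of an asymptotically CAT$(0)$ space of bounded geometry have uniformly bounded geometric dimension.

\paragraph{The method}

Replacing a probability measure by a measure on its approximate barycenters shrinks its support by a definite factor, whatever the number of atoms. Iterating this, we push arbitrary simplices into a complex whose dimension $n$ is determined at a single scale. This is a controlled form of the contractions of Rips complexes in \cite{Zar,DMS}, organized from scale to scale as in Reifenberg's argument. It is enough for Theorem \ref{C}.

It is not enough for Theorem \ref{A}, because a large separated set in Hilbert space may have a thin convex hull, as a regular simplex does. We therefore project the hull to $\R^{n+1}$ by a Gaussian matrix, as in Milman's proof of Dvoretzky's theorem \cite{Mil}. The image contains a large ball, but the matrix has no useful bound on its norm. We show, using Maurey's sampling argument \cite{Pis}, that it still keeps the errors small at a scale where the local entropy of $X$ is nearly maximal. Brouwer's theorem then bounds this entropy in terms of $n$.

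\paragraph{Outline of the paper}

Section \ref{sec:prelim} fixes notation and collects the facts we need about covers, convexity and Gaussian vectors. Section \ref{sec:cones} constructs the iterated barycenter map and proves Theorem \ref{C}. Section \ref{sec:growth} proves Theorems \ref{A} and \ref{B}. Section \ref{sec:questions} lists some questions.

\section{Preliminaries}\label{sec:prelim}

In this section we introduce two invariants of a space of bounded geometry, one topological and one metric. We then define convexity at large scales and recall three Gaussian estimates. Throughout the paper, $X$ is a geodesic space of bounded geometry, and $V$ and $\kappa$ are as in the introduction.

\subsection{Covers and local entropy}

For $R>0$, let $n(R)$ be the least integer $n$ for which $V$ has a cover by sets of uniformly bounded diameter such that:
\begin{itemize}
\item every point lies in at most $n+1$ of the sets;
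\item every subset of $V$ of diameter at most $R$ is contained in one of the sets.
\end{itemize}
The cover by the sets $V\cap B(v,R)$, $v\in V$, shows that $n(R)$ is finite. One of the standard definitions of asymptotic dimension \cite{BD} reads $\asdim X=\sup_R n(R)$.

A set is \textit{$t$-separated} if its distinct points are at distance at least $t$.

\begin{defn}
The \textit{local entropy} of $X$ at scale $s$ is
\[
E(s)=\max\{\log|A| : v\in V,\ A\subseteq V\cap B(v,s)\text{ is } (s/2)\text{-separated}\}.
\]
\end{defn}

The function $E$ is bounded on bounded intervals. A maximal $(s/2)$-separated subset of $V\cap B(v,s)$ gives a cover of this set by at most $e^{E(s)}$ balls of radius $s/2$ centered in $V$. Iterating, for every $v\in V$ and $j\ge1$,
\begin{equation}\label{eq:cover}
V\cap B(v,s)\text{ is covered by at most }\exp\Big(\sum_{i=0}^{j-1}E(2^{-i}s)\Big)\text{ balls of radius }2^{-j}s.
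\end{equation}

We write $\Prob(A)$ for the set of finitely supported probability measures on a set $A$, and $\Delta_s\subseteq\Prob(V)$ for those whose support has diameter at most $s$. Thus $\Delta_s$ is the Rips complex of $V$, a locally finite simplicial complex. We give these sets the $\ell^1$ topology. An \textit{atom} of a measure is a point of its support.

\subsection{Convexity at large scales}

A \textit{midpoint} of $y,y'$ is a point at distance $d(y,y')/2$ from both.

\begin{defn}\label{def:convex}
Let $p\ge2$, $0<c\le1$ and $\delta>0$. The space $X$ is \textit{$(p,c,\delta)$-convex at large scales} if there is $r_0$ such that, for all $s\ge r_0$, all points $x,y,y'$ at mutual distances at most $s$, and every midpoint $m$ of $y,y'$,
\begin{equation}\label{eq:convex}
d(x,m)^p\le\tfrac12d(x,y)^p+\tfrac12d(x,y')^p-c\,d(y,y')^p+\delta s^p.
\end{equation}
A geodesic space is \textit{$(p,c)$-uniformly convex} if \eqref{eq:convex} holds without its last term for all $x,y,y'$ and $m$.
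\end{defn}

CAT$(0)$ spaces are $(2,\frac14)$-uniformly convex \cite[II.1.9]{BH}. For $1<r<\infty$, every $L^r$-space is $(\max\{2,r\},c_r)$-uniformly convex for some $c_r>0$, see \cite{BCL}.

An \textit{asymptotic cone} of $X$ is an ultralimit of pointed spaces $(X,d/t_i,x_i)$, where $t_i\to\infty$, the base points $x_i$ are arbitrary and the ultrafilter is non-principal.

\begin{lem}\label{lem:cones}
If all asymptotic cones of $X$ are $(p,c)$-uniformly convex, then $X$ is $(p,c,\delta)$-convex at large scales for every $\delta>0$.
\end{lem}

\begin{proof}
Otherwise there are $s_i\to\infty$ and points $x_i,y_i,y_i',m_i$ violating \eqref{eq:convex} at scale $s_i$. Their limits violate uniform convexity in an ultralimit of $(X,d/s_i,x_i)$.
\end{proof}

\begin{lem}\label{lem:chart}
Let $0<\e\le1$.
\begin{enumerate}
\item[(1)] Let $\varphi$ be a chart with error $\e r$ on a ball of radius $r$. Let $y,z,w$ be points of this ball with $d(y,w)=t\,d(y,z)$ and $d(w,z)=(1-t)\,d(y,z)$, where $0\le t\le1$. Then
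\[
\|\varphi(w)-(1-t)\varphi(y)-t\varphi(z)\|\le3\sqrt\e\,r.
\]
\item[(2)] If $X$ is $\e$-Hilbertian, then it is $(2,\frac14,40\sqrt\e)$-convex at large scales.
\end{enumerate}
\end{lem}

\begin{proof}
In a Hilbert space we have
\begin{equation}\label{eq:stewart}
\|a-(1-t)u-tv\|^2=(1-t)\|a-u\|^2+t\|a-v\|^2-t(1-t)\|u-v\|^2.
\end{equation}
The chart changes squared distances by at most $5\e r^2$, so it changes an expression such as the right-hand side by at most $7\e r^2$. For the distances in $X$ between $w,y,z$, this expression vanishes. This proves (1).

For (2), take a chart on $B(y,s)$ and put $u=\frac12(\varphi(y)+\varphi(y'))$. By (1), we have $d(x,m)\le\|\varphi(x)-u\|+4\sqrt\e s$. Moreover $\|\varphi(x)-u\|\le2s$, and by \eqref{eq:stewart},
\[
\|\varphi(x)-u\|^2\le\tfrac12d(x,y)^2+\tfrac12d(x,y')^2-\tfrac14d(y,y')^2+7\e s^2.
\]
Squaring the first inequality gives \eqref{eq:convex} with $\delta=23\e+16\sqrt\e\le40\sqrt\e$.
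\end{proof}

\subsection{Gaussian projections}

Let $H$ be a finite-dimensional Hilbert space and $g$ a standard Gaussian vector in $H$. We use two classical facts \cite[Chapters 1 and 3]{LT}.
\begin{itemize}
\item \textit{Concentration.} If $F$ is $1$-Lipschitz, then $F(g)-\E F(g)\ge t$ with probability at most $e^{-t^2/2}$.
\item \textit{Sudakov's inequality.} There is an absolute constant $c_1\in(0,1]$ such that every finite $\frac15$-separated set $U\subseteq H$ satisfies $\E\max_{u\in U}\langle g,u\rangle\ge c_1\sqrt{\log|U|}$.
\end{itemize}
Let $g_1,\dots,g_q$ be independent copies of $g$, and define $\Gamma\colon H\to\R^q$ by $\Gamma u=(\langle g_i,u\rangle)_{i\le q}$.

\begin{lem}\label{lem:gauss}
There is an absolute constant $C_2\ge3$ such that the following hold.
\begin{enumerate}
\item[(1)] Let $W\subseteq H$ have at most $e^m$ elements, where $m\ge q$. With probability at least $1-e^{-m}$, we have $\|\Gamma w\|\le3\sqrt m\,\|w\|$ for all $w\in W$.
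\item[(2)] Let $U$ be a $\frac15$-separated subset of the unit ball of $H$ with $|U|=e^h$, where $h\ge C_2q$. With probability at least $\frac12$, we have $\|\Gamma u\|\le3\sqrt h$ for all $u\in U$, and the convex hull of $\Gamma(U)$ contains the ball of radius $c_1\sqrt h/4$ centered at $0$.
\end{enumerate}
\end{lem}

\begin{proof}
For a unit vector $w$, the vector $\Gamma w$ is standard Gaussian in $\R^q$. By concentration, $\|\Gamma w\|>\sqrt q+2\sqrt m$ with probability at most $e^{-2m}$. A union bound gives (1).

For a unit vector $\theta\in\R^q$, put $M(\theta)=\max_{u\in U}\langle\theta,\Gamma u\rangle$. The vector $\sum_i\theta_ig_i$ is standard Gaussian. By Sudakov's inequality and concentration, $M(\theta)<c_1\sqrt h/2$ with probability at most $e^{-c_1^2h/8}$. Take a $(c_1/12)$-net of the unit sphere of $\R^q$ with at most $(36/c_1)^q$ points. Outside an event of probability at most
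\[
(36/c_1)^qe^{-c_1^2h/8}+e^{-h},
\]
we have $M\ge c_1\sqrt h/2$ on the net and $\|\Gamma u\|\le3\sqrt h$ on $U$. This probability is at most $\frac12$ if $C_2$ is large. On the good event $M$ is $3\sqrt h$-Lipschitz, so $M\ge c_1\sqrt h/4$ on the whole sphere. Since $M$ is the support function of the convex hull of $\Gamma(U)$, this proves (2).
\end{proof}

\section{Dimension of asymptotic cones}\label{sec:cones}

The aim of this section is to prove Theorem \ref{C}. We first construct the iterated barycenter map, which will also be used in Section \ref{sec:growth}.

\subsection{Iterated barycenters}

Suppose that $X$ is $(p,c,\delta)$-convex at large scales, with threshold $r_0$, and that
\begin{equation}\label{eq:lambda}
\lambda:=6(\delta/c)^{1/p}\le\tfrac12.
\end{equation}
Put $R=\max\{r_0,p\kappa/\delta\}$ and $n=n(R)$. Thus $n<\infty$ and $n\le\asdim X$. For $\mu\in\Prob(V)$ and $y\in X$, define
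\[
F_\mu(y)=\int d(y,x)^p\,\mathrm d\mu(x),\qquad f_\mu=\min_{v\in V}F_\mu(v).
\]

\begin{lem}\label{lem:step}
For every $s\ge R$ there is a continuous map $\Phi_s\colon\Delta_s\to\Delta_{\lambda s}$ such that each atom $y$ of $\Phi_s(\mu)$ satisfies $F_\mu(y)\le f_\mu+\delta s^p$ and lies within distance $\frac52s$ of every atom of $\mu$.
\end{lem}

\begin{proof}
Let $\mu\in\Delta_s$. Evaluating $F_\mu$ at an atom gives $f_\mu\le s^p$. For $y\in V$, set
\[
w_\mu(y)=\max\{f_\mu+\delta s^p-F_\mu(y),\,0\}.
\]
If $w_\mu(y)>0$, then $F_\mu(y)<2s^p$. So $y$ is within $2^{1/p}s\le\frac32s$ of some atom of $\mu$, and within $\frac52s$ of all of them. Hence $w_\mu$ has finite support and depends continuously on $\mu$. Its total mass is at least $\delta s^p$. Let $\Phi_s(\mu)$ be the probability measure proportional to $w_\mu$.

It remains to bound the distance between two atoms $y,y'$ of $\Phi_s(\mu)$. Let $m$ be a midpoint of $y,y'$. We apply \eqref{eq:convex} at scale $5s$ to each atom $x$ of $\mu$ and integrate. This gives
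\[
F_\mu(m)\le f_\mu+\delta s^p-c\,d(y,y')^p+5^p\delta s^p.
\]
On the other hand, $F_\mu^{1/p}$ is $1$-Lipschitz and $m$ is within $\kappa$ of $V$. So $F_\mu(m)^{1/p}\ge f_\mu^{1/p}-\kappa$, and therefore
\[
F_\mu(m)\ge f_\mu-p\kappa s^{p-1}\ge f_\mu-\delta s^p.
\]
It follows that $c\,d(y,y')^p\le(2+5^p)\delta s^p\le6^p\delta s^p$, that is, $d(y,y')\le\lambda s$.
\end{proof}

The contraction factor $\lambda$ does not depend on the number of atoms of $\mu$. This is why a single integer $n$ works at every scale in the next proposition.

\begin{prop}\label{prop:theta}
There is a constant $D$ such that for every $s>0$ there is a continuous map $\Theta_s\colon\Delta_s\to\Prob(V)$ with the following property. Each measure $\Theta_s(\mu)$ has at most $n+1$ atoms, and each of them lies within distance $5s+D$ of every atom of $\mu$.
\end{prop}

\begin{proof}
Apply $\Phi_s,\Phi_{s/2},\Phi_{s/4},\dots$ in turn, for as long as the index is at least $R$. By \eqref{eq:lambda} these maps can be composed. We obtain a continuous map $\Psi_s\colon\Delta_s\to\Delta_R$, which is the inclusion if $s<R$. Every atom of $\Psi_s(\mu)$ is within $\frac52(s+\frac s2+\cdots)=5s$ of every atom of $\mu$.

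Let $\mathcal U$ be a cover of $V$ by non-empty sets as in the definition of $n(R)$, and let $D$ bound their diameters. Choose a point $v_U$ in each $U\in\mathcal U$. For $\nu\in\Delta_R$, let $\pi(\nu)$ be the probability measure proportional to
\[
\sum_{U\in\mathcal U}\max\Big\{\nu(U)-\frac{n+1}{n+2},\,0\Big\}\,\delta_{v_U}.
\]
The sum is finite, and it is nonzero because some $U$ contains the support of $\nu$. So $\pi$ is well defined and continuous. Any $n+2$ sets of measure greater than $\frac{n+1}{n+2}$ have a common point, so at most $n+1$ terms are nonzero. Each $U$ that contributes contains an atom of $\nu$. Thus $\Theta_s=\pi\circ\Psi_s$ has the required properties.
\end{proof}

\subsection{Compact subsets of cones}

We use Alexandroff's criterion \cite[Chapter V]{HW}. A compact metric space $K$ has dimension at most $n$ if, for every $\eta>0$, it admits a continuous map to a finite polyhedron of dimension at most $n$ whose fibers have diameter at most $\eta$.

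\begin{proof}[Proof of Theorem \ref{C}]
By Lemma \ref{lem:cones}, $X$ is $(p,c,\delta)$-convex at large scales for $\delta=12^{-p}c$, which satisfies \eqref{eq:lambda}. Let $n$ and $D$ be as above.

Let $K$ be a compact subset of an ultralimit of $(X,d/t_i,x_i)$, and let $\eta>0$. Choose a finite $\eta$-dense subset $\{z_1,\dots,z_k\}$ of $K$. Let $(\alpha_j)$ be a continuous partition of unity on $K$ such that $\alpha_j(z)>0$ only if $d(z,z_j)<2\eta$. By the definition of the ultralimit, there are $t\ge D/\eta$ among the $t_i$, and points $v_1,\dots,v_k\in V$, such that
\[
|d(v_j,v_l)/t-d(z_j,z_l)|\le\eta\qquad\text{for all } j,l.
\]
For $z\in K$, the measure $\mu_z=\sum_j\alpha_j(z)\delta_{v_j}$ belongs to $\Delta_s$, where $s=5\eta t$.

The map $z\mapsto\Theta_s(\mu_z)$ is continuous. Its values are measures with at most $n+1$ atoms, all in a fixed finite subset of $V$. Such measures form a finite polyhedron of dimension at most $n$. Suppose that $z$ and $z'$ have the same image, and pick $j,l$ with $\alpha_j(z)>0$ and $\alpha_l(z')>0$. Any atom of the common image is within $5s+D\le26\eta t$ of both $v_j$ and $v_l$. Hence $d(z_j,z_l)\le53\eta$ and $d(z,z')\le57\eta$. As $\eta$ is arbitrary, $\dim K\le n$.
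\end{proof}

When the cones are exactly isometric to subsets of uniformly convex Banach spaces, this already bounds the growth.

\begin{cor}\label{cor:banach}
Suppose that every asymptotic cone of $X$ embeds isometrically into a $(p,c)$-uniformly convex Banach space, with $p$ and $c$ fixed. Then $E(s)\le n\log5$ for all large $s$, where $n$ is given by Theorem \ref{C}. In particular, $X$ has polynomial growth.
\end{cor}

\begin{proof}
The cones are geodesic, and geodesics in a uniformly convex Banach space are segments. So each cone is isometric to a convex set. By Theorem \ref{C} this set contains no $(n+1)$-simplex, so it lies in an affine subspace of dimension at most $n$. A $\frac12$-separated subset of a unit ball of such a subspace has at most $5^n$ points. If $E(s_i)>n\log5$ along a sequence $s_i\to\infty$, some cone would contain $5^n+1$ such points. The last assertion follows from \eqref{eq:cover}.
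\end{proof}

\section{Growth of almost Hilbertian spaces}\label{sec:growth}

This section contains the proofs of Theorems \ref{A} and \ref{B}. The error $\e$ is now fixed, independently of $X$, while $n$ may be arbitrarily large. So we cannot argue in the limit as in Corollary \ref{cor:banach}, and all estimates must be uniform in $n$.

Let $X$ be $\e$-Hilbertian, where $\e>0$ is a small absolute constant to be chosen below. By Lemma \ref{lem:chart}, the results of Section \ref{sec:cones} apply with
\[
p=2,\qquad c=\tfrac14,\qquad\delta=40\sqrt\e,\qquad\lambda=12\sqrt\delta,
\]
once $\e$ is small enough for \eqref{eq:lambda} to hold. Let $R$, $n$ and $D$ be the resulting constants. In this section, $O(\cdot)$ hides absolute constants only.

\subsection{Barycenters in a chart}

Fix $x\in V$ and a large scale $s$, and divide the metric by $s$. If $s$ exceeds a threshold $s_1$ that does not depend on $x$, then in the rescaled metric $\kappa,R,D\le\e$, and there is a chart
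\[
\varphi\colon B(x,20)\to\ell^2\quad\text{with error }20\e,\qquad\varphi(x)=0.
\]
Put $V_1=V\cap B(x,1)$. For $\mu\in\Prob(V_1)$, let $b(\mu)=\int\varphi\,\mathrm d\mu$.

\begin{lem}\label{lem:hull}
For every $\mu\in\Prob(V_1)$ there is $v\in V\cap B(x,4)$ with $\|\varphi(v)-b(\mu)\|=O(\e^{1/6})$.
\end{lem}

\begin{proof}
Write $b=b(\mu)$. Choose $y\in B(x,5)$ for which $r=\|\varphi(y)-b\|$ is within $\e$ of its infimum over $B(x,5)$. Comparing with $x$ gives $r\le\|b\|+\e\le1+21\e$. Hence $\|\varphi(y)\|\le2+41\e$ and $d(x,y)\le3$.

The $\mu$-average of $\langle\varphi(z)-\varphi(y),b-\varphi(y)\rangle$ over $z$ equals $r^2$. So this quantity is at least $r^2$ for some atom $z$. Since $\|\varphi(z)-\varphi(y)\|\le5$, the choice $t=r^2/25$ gives
\[
\|b-(1-t)\varphi(y)-t\varphi(z)\|^2\le r^2-2tr^2+25t^2=r^2-r^4/25.
\]
Let $w$ be the point of a geodesic from $y$ to $z$ with $d(y,w)=t\,d(y,z)$. Then $w\in B(x,5)$, and Lemma \ref{lem:chart} gives
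\[
r-\e\le\|\varphi(w)-b\|\le r-r^3/50+60\sqrt\e.
\]
Thus $r=O(\e^{1/6})$. Any $v\in V$ within distance $\kappa$ of $y$ will do.
\end{proof}

\begin{lem}\label{lem:xi}
There are an absolute constant $C_1\ge20$ and a continuous map $\Xi\colon\Prob(V_1)\to\Prob(V\cap B(x,20))$ such that each measure $\Xi(\mu)$ has at most $n+1$ atoms, and each atom $y$ satisfies
\[
\|\varphi(y)-b(\mu)\|\le\gamma:=C_1\e^{1/6}.
\]
\end{lem}

\begin{proof}
We have $\Prob(V_1)\subseteq\Delta_2$. Set $\Xi=\Theta_{2\lambda}\circ\Phi_2$. For $y\in B(x,6)$,
\[
F_\mu(y)=\|\varphi(y)-b(\mu)\|^2+\int\|\varphi(z)-b(\mu)\|^2\,\mathrm d\mu(z)+O(\e).
\]
Let $y$ be an atom of $\Phi_2(\mu)$, and let $v$ be given by Lemma \ref{lem:hull}. By Lemma \ref{lem:step}, $y\in B(x,6)$ and $F_\mu(y)\le F_\mu(v)+4\delta$. Therefore $\|\varphi(y)-b(\mu)\|^2=O(\e^{1/3})$. By Proposition \ref{prop:theta}, there are at most $n+1$ atoms of $\Xi(\mu)$, and they lie within $10\lambda+D=O(\e^{1/4})$ of $y$. The lemma follows.
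\end{proof}

\subsection{An inequality for the local entropy}

Let $c_1$ and $C_2$ be the constants of Lemma \ref{lem:gauss}, and put
\[
j=\lceil\log_2(1/\gamma)\rceil,\qquad k=\lceil1/\gamma\rceil.
\]
As $\e\to0$ we have $\gamma\to0$ and $j\gamma\to0$. We now fix $\e=\e_0$, small enough for the preceding subsection and such that
\begin{equation}\label{eq:choice}
\e\le\tfrac1{200},\qquad\gamma\le\tfrac15,\qquad100\sqrt{j\gamma}\le c_1/16.
\end{equation}
The numbers $\e_0$, $\gamma$, $j$ and $k$ are absolute constants.

\begin{prop}\label{prop:entropy}
In the original metric of $X$, for every $s\ge s_1$,
\[
E(s)\le\max\Big\{C_2(n+1),\ \frac12\max_{0\le i<j}E(2^{-i}s)\Big\}.
\]
\end{prop}

\begin{proof}
Put $h=E(s)$ and suppose that the inequality fails. Then
\begin{equation}\label{eq:plateau}
h>C_2(n+1)\qquad\text{and}\qquad E(2^{-i}s)<2h\quad\text{for }0\le i<j.
\end{equation}
Choose $x\in V$ and an $(s/2)$-separated set $A\subseteq V\cap B(x,s)$ with $|A|=e^h$. Rescale by $s$, and take $\varphi$, $V_1$ and $\Xi$ as above. We will construct a continuous map from a ball of $\R^{n+1}$ to $\R^{n+1}$ that is close to the identity and has $n$-dimensional image.

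\medskip\noindent\textit{Step 1: rounding to a net.}
By \eqref{eq:cover} and \eqref{eq:plateau}, $V_1$ can be partitioned into at most $e^{2jh}$ sets of diameter at most $2\gamma$. Choose a point in each set, and let $\psi(y)$ be the image under $\varphi$ of the point chosen in the set containing $y$. Then $Q=\psi(V_1)$ satisfies
\[
|Q|\le e^{2jh},\qquad\|\psi(y)-\varphi(y)\|\le3\gamma\quad\text{for } y\in V_1.
\]

For $a\in A$, put $u_a=\varphi(a)/2$. These vectors are $\frac15$-separated and have norm at most $\frac35$. For $\nu\in\Prob(A)$, put
\[
u(\nu)=\int u_a\,\mathrm d\nu(a),\qquad\xi(\nu)=\Xi\big(\tfrac12\delta_x+\tfrac12\nu\big).
\]
Since $\varphi(x)=0$, we have $b(\frac12\delta_x+\frac12\nu)=u(\nu)$. By Lemma \ref{lem:xi}, an atom $y$ of $\xi(\nu)$ satisfies $d(x,y)\le\frac35+\gamma+20\e\le1$. So $y\in V_1$, and
\begin{equation}\label{eq:near}
\|\psi(y)-u(\nu)\|\le4\gamma.
\end{equation}
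For a tuple $\tau=(a_1,\dots,a_k)\in A^k$, let $u_\tau=\frac1k\sum_iu_{a_i}$. Applying \eqref{eq:near} to the empirical measure of $\tau$, we choose $z_\tau\in Q$ with $\|z_\tau-u_\tau\|\le4\gamma$.

\medskip\noindent\textit{Step 2: choosing a projection.}
Let $H$ be the span of the finite set $\varphi(V_1)$. We apply Lemma \ref{lem:gauss} with $q=n+1$. We use part (2) for the set $\{u_a\}$, and part (1) for the at most $e^{kh}$ vectors $z_\tau-u_\tau$ and for the at most $e^{4jh}$ vectors of $Q-Q$. The total probability of failure is at most $\frac12+2e^{-h}<1$. Hence there is a linear map $\Gamma\colon H\to\R^{n+1}$ such that:
\begin{enumerate}
\item[(a)] the convex hull of the $\Gamma u_a$ contains the ball $B$ of radius $\rho=c_1\sqrt h/4$ centered at $0$;
\item[(b)] $\|\Gamma u_a\|\le3\sqrt h$ for all $a\in A$;
\item[(c)] $\|\Gamma(z_\tau-u_\tau)\|\le12\gamma\sqrt{kh}$ for all $\tau\in A^k$;
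\item[(d)] $\|\Gamma(z-z')\|\le6\sqrt{jh}\,\|z-z'\|$ for all $z,z'\in Q$.
\end{enumerate}

\medskip\noindent\textit{Step 3: the projection keeps the errors small.}
We claim that for every $\nu\in\Prob(A)$ and every atom $y$ of $\xi(\nu)$,
\begin{equation}\label{eq:claim}
\|\Gamma\psi(y)-\Gamma u(\nu)\|\le\rho/4.
\end{equation}
Let $\tau$ consist of $k$ independent samples from $\nu$, with $\Gamma$ fixed. By independence and (b),
\[
\E\Big[\|u_\tau-u(\nu)\|^2+\frac1{9h}\|\Gamma(u_\tau-u(\nu))\|^2\Big]\le\frac2k\le2\gamma.
\]
So some $\tau$ satisfies both
\[
\|u_\tau-u(\nu)\|\le\sqrt{2\gamma}\qquad\text{and}\qquad\|\Gamma(u_\tau-u(\nu))\|\le3\sqrt{2\gamma h}.
\]
For this $\tau$, inequality \eqref{eq:near} gives $\|\psi(y)-z_\tau\|\le8\gamma+\sqrt{2\gamma}\le10\sqrt\gamma$. Both $\psi(y)$ and $z_\tau$ belong to $Q$. Using (d), (c) and $k\le2/\gamma$, we obtain
\begin{align*}
\|\Gamma\psi(y)-\Gamma u(\nu)\|
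&\le\|\Gamma(\psi(y)-z_\tau)\|+\|\Gamma(z_\tau-u_\tau)\|+\|\Gamma(u_\tau-u(\nu))\|\\
&\le60\sqrt{j\gamma h}+12\sqrt{2\gamma h}+3\sqrt{2\gamma h}\\
&\le100\sqrt{j\gamma h}.
\end{align*}
By \eqref{eq:choice}, this is at most $\rho/4$.

\medskip\noindent\textit{Step 4: the contradiction.}
Choose finitely many points $w_i\in B$ and a continuous partition of unity $(\alpha_i)$ on $B$ such that $\alpha_i(w)>0$ only if $\|w-w_i\|\le\rho/4$. By (a), there are $\nu_i\in\Prob(A)$ with $\Gamma u(\nu_i)=w_i$. The measure $\nu_w=\sum_i\alpha_i(w)\nu_i$ depends continuously on $w$, and $\|\Gamma u(\nu_w)-w\|\le\rho/4$. Define
\[
T\colon B\to\R^{n+1},\qquad T(w)=\int\Gamma\psi(y)\,\mathrm d\xi(\nu_w)(y).
\]
This map is continuous, and \eqref{eq:claim} gives $\|T(w)-w\|\le\rho/2$ for all $w\in B$.

If $\|z\|\le\rho/2$, the map $w\mapsto z+w-T(w)$ sends $B$ to itself. By Brouwer's theorem it has a fixed point, so $z\in T(B)$. Thus $T(B)$ contains a ball of $\R^{n+1}$. But each $T(w)$ is a convex combination of at most $n+1$ points of the finite set $\Gamma(Q)$. So $T(B)$ lies in a finite union of affine subspaces of dimension at most $n$, which is absurd.
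\end{proof}

\subsection{Doubling and virtually abelian groups}

\begin{proof}[Proof of Theorem \ref{A}]
Let $M(t)=\sup_{s\le t}E(s)$, which is finite. For $t\ge s_1$, Proposition \ref{prop:entropy} gives
\[
M(t)\le\max\{M(s_1),\ C_2(n+1),\ M(t)/2\}.
\]
Hence $E$ is bounded. Let $L=\limsup_{s\to\infty}E(s)$. The same proposition gives $L\le\max\{C_2(n+1),L/2\}$, so $L\le C_2(n+1)$. In particular, $E(s)\le2C_2(n+1)$ for all large $s$.

A ball of radius $r$ in $X$ lies in the $\kappa$-neighborhood of $V\cap B(v,r+2\kappa)$ for some $v\in V$. We apply \eqref{eq:cover} with two halvings. For large $r$, the ball is covered by $e^{4C_2(n+1)}$ balls of radius $(r+2\kappa)/4+\kappa\le r/2$. Since $n\le\asdim X$, this is the stated covering bound, and the growth bound follows by iteration.

Finally, let $r$ be large and take a maximal $r$-separated subset of $X$. The balls of radius $2r$ around its points form a cover in which every set of diameter at most $r$ lies in some member. By the covering bound, the multiplicity of this cover is bounded independently of $r$. So $\asdim X$ is finite.
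\end{proof}

\begin{proof}[Proof of Theorem \ref{B}]
Let $G$ act properly and cocompactly on $X$, and fix $o\in X$. Then $X$ has bounded geometry, with $V=Go$, and $G$ is finitely generated and quasi-isometric to $X$. By Theorem \ref{A}, $G$ has polynomial growth. By Gromov's theorem \cite{Gro81}, it has a torsion-free nilpotent subgroup $G_0$ of finite index.

Suppose that $G_0$ is not abelian. Let $z\ne1$ belong to the last non-trivial term of its lower central series. Then $z$ is central in $G_0$, and the word length of $z^m$ is $O_z(\sqrt m)$, see \cite[Chapter 14]{DK}. So $a_m=d(o,z^mo)$ tends to infinity and is at most a constant times $\sqrt m$.

Let $K$ be such that every point of $X$ is within $K$ of $G_0o$. Since $z$ is central, $d(w,z^mw)\ge a_m-2K$ for every $w\in X$. Take for $w$ a midpoint of $o$ and $z^mo$. Then $z^mw$ is a midpoint of $z^mo$ and $z^{2m}o$. For large $m$, two applications of \eqref{eq:convex} at scale $2a_m$ give
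\begin{align*}
d(w,z^{2m}o)^2&\le\tfrac12a_{2m}^2+\tfrac14a_m^2+4\delta a_m^2,\\
d(w,z^mw)^2&\le\tfrac18a_m^2+\tfrac12d(w,z^{2m}o)^2-\tfrac14a_m^2+4\delta a_m^2\le\tfrac14a_{2m}^2+6\delta a_m^2.
\end{align*}
By \eqref{eq:lambda} we have $\delta\le1/576$. It follows that $a_{2m}\ge1.9\,a_m$ for all large $m$. Since $1.9>\sqrt2$, this contradicts the upper bound on $a_m$. Hence $G_0$ is abelian.

For the last assertion, take for $X$ the Cayley graph. A map satisfying \eqref{eq:global} on the vertices extends to the edges at the cost of increasing $K$.
\end{proof}

\section{Questions}\label{sec:questions}

The constant $\e_0$ given by our proof is very small, while the comb shows that the conclusion of Theorem \ref{A} fails at distortion $\sqrt3$.

\begin{ques}
What is the infimum of the numbers $L$ such that some graph of bounded degree that is not doubling embeds quasi-isometrically into Hilbert space with multiplicative distortion $L$?
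\end{ques}

Section \ref{sec:cones} applies to all uniformly convex targets of power type, and Corollary \ref{cor:banach} treats them when the error tends to zero. The Gaussian projection in Proposition \ref{prop:entropy} is specific to Hilbert space.

\begin{ques}
Let $1<r<\infty$. Does Theorem \ref{A} hold for charts with values in $L^r$, with constants depending on $r$?
\end{ques}

Theorem \ref{B} shows that an almost Hilbertian group is virtually abelian. For CAT$(0)$ cones, Theorem \ref{C} gives only finite dimension.

\begin{ques}
Is every amenable asymptotically CAT$(0)$ group virtually abelian?
\end{ques}

\begin{thebibliography}{Gro99}

\bibitem[BCL]{BCL} K. Ball, E. A. Carlen and E. H. Lieb, \textit{Sharp uniform convexity and smoothness inequalities for trace norms}, Invent. Math. 115 (1994), 463--482.

\bibitem[BD]{BD} G. Bell and A. Dranishnikov, \textit{Asymptotic dimension}, Topology Appl. 155 (2008), 1265--1296.

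\bibitem[BS]{BS} I. Benjamini and O. Schramm, \textit{Every graph with a positive Cheeger constant contains a tree with a positive Cheeger constant}, Geom. Funct. Anal. 7 (1997), 403--419.

\bibitem[Bou]{Bou} J. Bourgain, \textit{The metrical interpretation of superreflexivity in Banach spaces}, Israel J. Math. 56 (1986), 222--230.

\bibitem[BH]{BH} M. R. Bridson and A. Haefliger, \textit{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem[CTV]{CTV} Y. de Cornulier, R. Tessera and A. Valette, \textit{Isometric group actions on Hilbert spaces: growth of cocycles}, Geom. Funct. Anal. 17 (2007), 770--792.

\bibitem[DK]{DK} C. Dru\c{t}u and M. Kapovich, \textit{Geometric group theory}, Amer. Math. Soc. Colloq. Publ. 63, 2018.

\bibitem[DMS]{DMS} M. G. Durham, Y. Minsky and A. Sisto, \textit{Asymptotically CAT(0) spaces, $\mathcal Z$-structures, and the Farrell--Jones Conjecture}, arXiv:2504.17048.

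\bibitem[DH]{DH} J. Dydak and J. Higes, \textit{Asymptotic cones and Assouad--Nagata dimension}, Proc. Amer. Math. Soc. 136 (2008), 2225--2233.

\bibitem[Gro81]{Gro81} M. Gromov, \textit{Groups of polynomial growth and expanding maps}, Publ. Math. IH\'ES 53 (1981), 53--78.

\bibitem[Gro99]{Gro99} M. Gromov, \textit{Metric structures for Riemannian and non-Riemannian spaces}, with appendices by M. Katz, P. Pansu and S. Semmes, Birkh\"auser, 1999.

\bibitem[HW]{HW} W. Hurewicz and H. Wallman, \textit{Dimension theory}, Princeton University Press, 1941.

\bibitem[Kar]{Kar} A. Kar, \textit{Asymptotically CAT(0) groups}, Publ. Mat. 55 (2011), 67--91.

\bibitem[Kle]{Kle} B. Kleiner, \textit{The local structure of length spaces with curvature bounded above}, Math. Z. 231 (1999), 409--456.

\bibitem[Kra]{Kra} C. Kravaris, \textit{$L_1$ and $L_2$ embeddings of the symmetric group}, arXiv:2512.09226.

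\bibitem[LT]{LT} M. Ledoux and M. Talagrand, \textit{Probability in Banach spaces}, Springer, 1991.

\bibitem[Mil]{Mil} V. D. Milman, \textit{A new proof of A. Dvoretzky's theorem on cross-sections of convex bodies}, Funct. Anal. Appl. 5 (1971), 288--295.

\bibitem[NS]{NS} A. Naor and L. Silberman, \textit{Poincar\'e inequalities, embeddings, and wild groups}, Compos. Math. 147 (2011), 1546--1572.

\bibitem[Pis]{Pis} G. Pisier, \textit{Remarques sur un r\'esultat non publi\'e de B. Maurey}, S\'eminaire d'analyse fonctionnelle 1980--1981, expos\'e V, \'Ecole Polytechnique.

\bibitem[Rei]{Rei} E. R. Reifenberg, \textit{Solution of the Plateau problem for $m$-dimensional surfaces of varying topological type}, Acta Math. 104 (1960), 1--92.

\bibitem[Zar]{Zar} M. C. B. Zaremsky, \textit{Bestvina--Brady discrete Morse theory and Vietoris--Rips complexes}, Amer. J. Math. 144 (2022), 1177--1200.

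\end{thebibliography}

\end{document}
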